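\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sch}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Planch}{{\operatorname{Planch}}}

\begin{document}
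\numberwithin{equation}{section}
\setcounter{tocdepth}{2}
\title[Howe duality beyond the first occurrence]{Euler factorization and non-vanishing of Howe duality beyond the first occurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis conjectured that the global theta pairing of a tempered automorphic representation is the Euler product of the hermitian forms of a local Plancherel formula. He proved this when the theta lift is cuspidal, which for a non-zero lift happens only once in a Witt tower.

This paper proves the factorization for every square-integrable lift of a tempered cuspidal representation to the larger member of a symplectic-orthogonal or unitary dual pair. It follows from a Rallis inner product formula for residual lifts, which needs only a weak condition at one place instead of temperedness. It is also shown that the local factors at real places are non-zero exactly when the local theta lift is. This holds for all irreducible representations, and settles the remaining cases of a conjecture of Gan, Qiu and Takeda.
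\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to compute the Petersson norm of a theta lift which need not be cuspidal, and to decide when the answer is zero.

The setting is that of \cite{Sa}. One has a symplectic-orthogonal or unitary dual pair $G_1\times G_2=G(V)\times G(W)$ over a number field $k$. The spaces $V,W$ have dimensions $m,n$ over $E$, which is $k$ or a quadratic extension. Put $d=n+1$, $n$ or $n-1$, according as $V$ is quadratic, hermitian or symplectic, and assume $m\ge d$, so that $G_2$ is the smaller group. Let $\pi$ be a tempered cuspidal representation of $G_2$. The Petersson product on its theta lift defines a hermitian form $J^\Aut_\pi$ on the oscillator representation. At each place, the Plancherel formula of \cite[\S 3]{Sa} supplies a form $J^\Planch_{\pi_v}$. The global conjecture of \cite[\S 4.1]{Sa} predicts that
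\begin{equation}\label{Euler}
J^\Aut_\pi=c\prod_v^* J^\Planch_{\pi_v}
\end{equation}
with $c$ rational, the product being regularized by a partial $L$-value. Two questions are left open there.

The first is global. The main theorem of \cite{Sa} gives \eqref{Euler} when the lift is cuspidal, apart from the lift from $\mathrm{Sp}_n$ to the split $\mathrm O_{2n+2}$. These restrictions come from the Rallis inner product formula. In Weil's convergent range that formula needs no cuspidality \cite{We,Li}. Outside it, the theta integral has to be regularized \cite{KR94}, and the formulas of Yamana \cite{Ya} and of Gan, Qiu and Takeda \cite[Theorem 1.2]{GQT} assume that all lower lifts in the Witt tower vanish. To my knowledge these are the most general formulas available.

The second is local. If $J^\Planch_{\pi_v}\ne0$ then $\pi_v$ has a non-zero theta lift, and at Archimedean places the converse is only stated as an expectation in \cite{Sa}. It is the tempered case of a conjecture on doubling zeta integrals from \cite[\S 11]{GQT}, proved there except at the real places where $V$ has a signature. Because of this exception, the non-vanishing criterion \cite[Theorem 1.3]{GQT} is incomplete. Ichino \cite[Proposition 7.1]{Ic} has since settled the case of tempered representations of real unitary groups, by means of the local Gan--Gross--Prasad conjecture.

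I answer both questions. Section \ref{sec:doubling} collects the facts to be quoted. In section \ref{sec:local} I prove the conjecture of Gan, Qiu and Takeda for all irreducible representations of real symplectic, metaplectic and unitary groups (Theorem \ref{localtheorem} and Corollary \ref{localcor}). The key step is to write each constituent of a degenerate principal series as a quotient of an oscillator representation tensored with a finite-dimensional one, with a sharp bound on the weights of the latter.

In section \ref{sec:global} I prove the inner product formula for $m\ge d+2$ with no cuspidality assumption on the lift and no excluded dual pair (Theorem \ref{RIP}). Its hypothesis concerns a single finite place, and holds if $\pi$ is tempered or merely has a generic Arthur parameter. The proof uses neither the regularized theta integral nor the second term identity. The main result (Theorem \ref{globaltheorem}) is then that \eqref{Euler} holds whenever its left-hand side is defined. This gives the conjecture of \cite{Sa}, and the local theorem turns it into a non-vanishing criterion.

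\subsection{Sources of the methods}

Comparing non-singular Fourier coefficients through Tamagawa numbers is the method of Siegel and Weil \cite{We}. The holomorphy of local Whittaker integrals is due to Karel and Wallach, and their interpolation by adding hyperbolic planes appears in \cite{Ku97}. Test functions with regular support are a familiar device in arithmetic theta lifting, see \cite{Liu}. In section \ref{sec:local}, the idea of multiplying two oscillator representations to reach a contradiction is taken from the proof of the conservation relation \cite{KR05,SZ}, and tensoring with finite-dimensional modules is in the spirit of Zuckerman's translation principle.

\section{Dual pairs and the doubling method}\label{sec:doubling}

\subsection{Groups}

Let $V$ be $\epsilon$-hermitian and $W$ be $(-\epsilon)$-hermitian, with $n\ge1$, and set
\[ s_0=\frac{m-d}2\ge0. \]
In global statements $W$ is not the split quadratic plane, whose isometry group has no discrete spectrum. Fix a non-trivial character $\psi$ of $\A/k$, and let $\omega$ be the oscillator representation. As in \cite{Sa}, the groups are really the $\CC^1$-covers which act on $\omega$, and their representations are genuine. The central $\CC^1$ is suppressed in all integrals.

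Measures are Tamagawa measures, with convergence factor $\frac12$ at each place for orthogonal groups. The isometry group $H$ of a non-zero $\epsilon$-hermitian space, of dimension at least $3$ in the quadratic case, then satisfies \cite[\S 2]{GQT}
\begin{equation}\label{tau}
\operatorname{vol}([H])=[E:k],\qquad [H]:=H(k)\backslash H(\A).
\end{equation}

Over a local or global field, $V^{(j)}$ denotes $V$ with $j$ hyperbolic planes removed. The \emph{complementary space} is $V'=V^{(2s_0)}$, of dimension $2d-m$. Locally, an irreducible representation of $G_2$ \emph{occurs for $V$} if it is a quotient of $\omega$, that is, if its theta lift is non-zero. By convention, nothing occurs for a space that does not exist. Occurrence persists when hyperbolic planes are added \cite{MVW}. At Archimedean places I work with Harish-Chandra modules unless stated otherwise.

\subsection{The doubled oscillator representation}

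For the following, see \cite[\S\S 3.1--3.2]{Sa} and \cite{GQT}. Let $\GG\supset G_2\times G_2$ be the group of $W\oplus(-W)$. Let $\PP=MN$ be the stabilizer of the diagonal, which we identify with $E^n$. Let $\B$ be the space of $\epsilon$-hermitian forms on $E^n$, which is dual to $N$, and let $Q:V^n\to\B$ be the Gram matrix map.

The representation $\omega\otimes\bar\omega$ extends to $\GG$ and is realized on $\Sch(V^n)$. The diagonal $G_1$ acts through $V^n$, an element $b\in N$ acts by $\psi(\langle b,Q(x)\rangle)$, and a Weyl element $w$ acts by the Fourier transform. Globally, the theta series
\[ \Theta(g,h;\Phi)=\sum_{x\in V^n(k)}(g\Phi)(h^{-1}x) \]
of $\Phi=\Phi_1\otimes\bar\Phi_2$ restricts to $\theta(g_1,h;\Phi_1)\overline{\theta(g_2,h;\Phi_2)}$, where $\theta$ is the theta kernel of $\omega$.

The function $f_\Phi(g)=(g\Phi)(0)$ lies in $I(s_0)$, where $I(s)$ is the normalized induction from $\PP$ of $|\det|_E^s$ times a fixed unitary character. Let $R(V)\subset I(s_0)$ be the space of all $f_\Phi$. One has
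\begin{equation}\label{coeff}
f_{\Phi_1\otimes\bar\Phi_2}(g,1)=\langle\omega(g)\Phi_1,\Phi_2\rangle .
\end{equation}
Fix a maximal compact subgroup $\KK$ with $\GG=\PP\KK$. A section $f_s\in I(s)$ is \emph{standard} if its restriction to $\KK$ is $\KK$-finite and independent of $s$. A \emph{family} is a finite linear combination of right translates of standard sections. It \emph{passes through} $f_{s_0}$.

\subsection{Zeta integrals}

Locally or globally, put
\[ Z(f_s,\varphi_1,\varphi_2)=\int_{G_2}f_s(g,1)\overline{\langle\pi(g)\varphi_1,\varphi_2\rangle}\,dg. \]
If $\pi$ is not unitary, one integrates against matrix coefficients of $\pi^\vee$. The integral converges for $\re s\gg0$ and continues meromorphically \cite{PSR,LR}. For cuspidal $\pi$ it is given by the Siegel Eisenstein series $\E(g,f_s)=\sum_{\gamma\in\PP(k)\backslash\GG(k)}f_s(\gamma g)$:
\begin{equation}\label{basic}
Z(f_s,\varphi_1,\varphi_2)=\int_{[G_2]^2}\E((g_1,g_2),f_s)\overline{\varphi_1(g_1)}\varphi_2(g_2)\,dg_1dg_2.
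\end{equation}

Over a local field, for a subquotient $X$ of $I(s_0)$, write
\[ \HH(X,\pi)=\Hom_{G_2\times G_2}(X,\pi\otimes\pi^\vee). \]
The local integrals have poles of bounded order at $s_0$. Their leading Laurent coefficient is a non-zero element $Z^*\in\HH(I(s_0),\pi)$, proportional to the value of $Z/L(s+\frac12,\pi)$ \cite[Theorem 5.2]{Ya}. For unramified data $Z=L(s+\frac12,\pi)/\Delta(s)$, where $\Delta$ is a product of abelian $L$-factors whose Euler product converges absolutely for $\re s>\frac12$.

For tempered $\pi$ the integral converges absolutely when $\re s>-\frac12$ \cite[Lemma 9.5]{GI}, and $Z^*$ is its value at $s_0$. By \eqref{coeff}, the Plancherel form of \cite{Sa} is
\begin{equation}\label{JPlanch}
J_\pi^\Planch(\Phi_1\otimes\bar\Phi_2)=\sum_\varphi Z(f_{\Phi_1\otimes\bar\Phi_2},\varphi,\varphi),
\end{equation}
summed over an orthonormal basis of $\pi$.

\subsection{Non-Archimedean places}\label{ssnonarch}

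At a finite place where $E$ remains a field, I use the following known results. In the first three, $m>d$.
\begin{enumerate}
\item[(N1)] The map $\Phi\mapsto f_\Phi$ identifies $R(V)$ with the $G_1$-coinvariants of $\Sch(V^n)$ \cite{Ra84,MVW}.
\item[(N2)] The module $R(V)$ has a unique irreducible submodule. The quotient by it is $R(V')$, or zero if $V'$ does not exist. This is due to Kudla, Rallis, Sweet and Yamana; see \cite[\S 7]{GI}.
\item[(N3)] If $\pi$ occurs for $V$, then $\HH(I(s_0)/R(V),\pi)=0$. Indeed, this quotient is zero or is the module $R$ of the space of dimension $2d-m$ in the companion Witt tower, while the first occurrences in the two towers add up to $2d+2$ \cite{SZ}. For symplectic $V$, the companion tower is the twist by $\det$.
\item[(N4)] If all data are unramified and $\pi$ occurs for some $V^{(j)}$ of dimension $d-l<d$, then the Satake parameter of $\pi$ is that of its lift together with the eigenvalues $q_E^{(l-1)/2},q_E^{(l-3)/2},\dots,q_E^{(1-l)/2}$ \cite{Ra82,Ku86}. Here parameters are taken in the $L$-groups of \cite[\S 2.3]{Sa}.
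\end{enumerate}

\begin{lemma}\label{rigidity}
Let $m>d$, and suppose that $\pi$ occurs for $V$ but not for $V'$. For every non-zero submodule $R_0\subset R(V)$,
\[ \HH(R(V)/R_0,\pi)=\HH(I(s_0)/R_0,\pi)=0. \]
\end{lemma}

\begin{proof}
By (N2), $R(V)/R_0$ is a quotient of $R(V')$, hence of the doubled oscillator representation of $V'$. This gives the first vanishing. The second follows from the first and (N3).
\end{proof}

\section{Non-vanishing of the local factors}\label{sec:local}
\setcounter{subsubsection}{0}

In this section the base field $F$ is local of characteristic zero. The result to be proved is the real analog of (N3).

\begin{theorem}\label{localtheorem}
Let $F=\RR$, and let $V$ be quadratic, or hermitian over $\CC$, with $m\ge d$. If an irreducible admissible representation $\pi$ of $G_2$ occurs for $V$, then $\HH(I(s_0)/R(V),\pi)=0$.
\end{theorem}

\begin{corollary}\label{localcor}
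For any $F$ and any $m\ge d$, an irreducible representation $\pi$ occurs for $V$ if and only if $Z^*$ is non-zero on $R(V)$. If $\pi$ is tempered, this is equivalent to $J^\Planch_\pi\ne0$.
\end{corollary}

Until the proof of the corollary we are in the situation of the theorem. Put $\kappa=2$ in the quadratic case and $\kappa=1$ in the hermitian case, so that
\[ d=n+\kappa-1. \]
The groups $G_2$ and $\GG$ are connected, so we may work with modules for their Lie algebras. Let $\g$ be the Lie algebra of the isometry group of $W$. Let $\omega_{p,q}$ be the Fock module for signature $(p,q)$, on which $\g$ acts through the ambient symplectic Lie algebra. Then $\bar\omega_{p,q}=\omega_{q,p}$ and $\omega_{p,q}\otimes\omega_{p',q'}=\omega_{p+p',q+q'}$. We choose $\KK$ to contain a maximal compact subgroup of $G_2\times G_2$.

\subsection{Degenerate principal series}

All the doubled oscillator representations are representations of one double cover of $\mathrm{Sp}_{2n}(\RR)$, resp.\ $\mathrm U(n,n)$. Let $\chi_+,\chi_-$ be the characters by which its Siegel parabolic acts on $\Phi\mapsto\Phi(0)$, for the signatures $(1,0)$ and $(0,1)$. They satisfy $\chi_+^\kappa=\chi_-^\kappa$.

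For arbitrary integers $p,q$, let $I(p,q)$ be the unnormalized induction of $\chi_+^p\chi_-^q$. It depends only on $p+q$ and on $q$ modulo $\kappa$. Multiplication of functions is an equivariant map
\[ I(p,q)\otimes I(p',q')\to I(p+p',q+q'). \]
If $V$ has signature $(p,q)$, then $I(s_0)=I(p,q)$ and $I(-s_0)=I(d-q,d-p)$. These two modules have the same composition factors, since their normalized inducing characters are Weyl conjugate. Write $R(p,q)=R(V)$.

A dominant weight $\Lambda=(\Lambda_1\ge\dots\ge\Lambda_n)$ of $\mathfrak{gl}_n$, with representation $\tau_\Lambda$, will stand for the $\KK$-type $\tau_\Lambda$ in the quadratic case and $\tau_\Lambda\boxtimes\tau_\Lambda^\vee$ in the hermitian case. Put $\Lambda_j=+\infty$ for $j<1$ and $\Lambda_j=-\infty$ for $j>n$. The following facts are in \cite{KR90,Sah,Le94,Le96,LZ97,LZ98}.

\begin{enumerate}
\item[(R1)] The $\KK$-types of $I(p,q)$ are the dominant $\Lambda\in(\frac{p-q}2+\kappa\Z)^n$, each with multiplicity one. Those reached from $\Lambda$ by the non-compact part of the Lie algebra are exactly the dominant weights $\Lambda\pm\kappa e_j$, with the following \emph{blocked} steps omitted:
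\begin{align*}
\Lambda\to\Lambda+\kappa e_j&\quad\text{if }\Lambda_j=j-1-\tfrac{p+q}2,\\
\Lambda\to\Lambda-\kappa e_j&\quad\text{if }\Lambda_j=\tfrac{p+q}2-n+j.
\end{align*}
\item[(R2)] For $p,q\ge0$, the $\KK$-types of $R(p,q)$ are those with
\[ \Lambda_{p+1}\le\tfrac{p-q}2\le\Lambda_{n-q}. \]
\end{enumerate}

Let $x\ge0$ with $2x\in\kappa\Z$. By (R1), the $\KK$-types with $\Lambda_1\le x$ and $\Lambda_n\ge-x$ span a finite-dimensional submodule
\[ D_x\subset I(-2x,0). \]
All coordinates of its weights for a compact Cartan subalgebra lie in $[-x,x]$. The same is true of its restriction to either copy of $\g$, because a compact Cartan subalgebra of $\g\times\g$ is one of $\GG$, with the same coordinates up to order and sign.

\subsection{Constituents as quotients of tensor products}

\begin{proposition}\label{cover}
Let $p,q\ge0$ and $m=p+q\ge d$. Let $L$ be an irreducible subquotient of $I(p,q)/R(p,q)$. There are integers $a,b\ge0$ such that:
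\begin{enumerate}
\item $x:=\frac{m+a+b}2-d$ is non-negative and $2x\in\kappa\Z$;
\item $L$ is a quotient of $R(a,b)\otimes D_x$;
\item $\min(p+b,q+a)<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We locate $L$ in $I^-=I(d-q,d-p)$. Let $a,b$ range over the non-negative integers with $a\equiv d-q$ and $b\equiv d-p$ modulo $\kappa$, and consider the conditions
\[ (A_a):\ \Lambda_{a+1}\le a+\tfrac m2-d,\qquad (B_b):\ \Lambda_{n-b}\ge d-\tfrac m2-b. \]
By (R1), the blocked steps of $I^-$ are exactly those which lead out of one of these conditions. Thus each condition defines a submodule. The conditions weaken as $a$ or $b$ grows, and are vacuous for $a\ge n$, resp.\ $b\ge n$.

Define the \emph{label} of $\Lambda$ to be $(a,b)$, where $a$ and $b$ are the least values for which the conditions hold. Let $X_{a,b}$ be the submodule defined by $(A_a)$ and $(B_b)$. Its $\KK$-types with label other than $(a,b)$ span a submodule; call the quotient $L_{a,b}$.

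The $\KK$-types of $L_{a,b}$ are the dominant weights whose coordinates lie in certain intervals. Any two of them are joined inside this set through their coordinatewise maximum: to reach the maximum, repeatedly raise the first coordinate that falls short of it. Steps inside the set are not blocked in either direction. Hence $L_{a,b}$ is irreducible or zero. These modules account for all $\KK$-types, so $L\simeq L_{a,b}$ for some $(a,b)$.

Fix a $\KK$-type $\Lambda$ of $L$, and put $u=\frac{a-b}2$. With $x$ as in (1), the two conditions read
\begin{equation}\label{AB}
\Lambda_{a+1}\le u+x,\qquad \Lambda_{n-b}\ge u-x.
\end{equation}

(1) We have $2x=(a+q-d)+(b+p-d)\in\kappa\Z$. If $a+b<n$, then $\Lambda_{a+1}\ge\Lambda_{n-b}$, and \eqref{AB} gives $x\ge0$. If $a+b\ge n$, then $m\ge d$ gives $2x\ge n-d=1-\kappa$, and again $x\ge0$.

(2) Consider the multiplication map
\[ R(a,b)\otimes D_x\to I(a-2x,b)=I^-. \]
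A highest weight of the source is a highest weight of $R(a,b)$ plus a weight of $D_x$. By (R2) it satisfies \eqref{AB}, so the image lies in $X_{a,b}$. It remains to find a $\KK$-type with label $(a,b)$ in the image.

Let $\Lambda^*_j=u+x$ if $\Lambda_j\ge u+x$, and $\Lambda^*_j=u-x$ otherwise. Then $\Lambda^*-(u,\dots,u)$ has the form $(x,\dots,x,-x,\dots,-x)$, which is a $\KK$-type of $D_x$. The one-dimensional $\KK$-type $(u,\dots,u)$ of $R(a,b)$ is spanned by a nowhere vanishing function. Therefore $\Lambda^*$ occurs in the image.

If $a\ge\kappa$, then $\Lambda$ violates $(A_{a-\kappa})$, which means that $\Lambda_{a-\kappa+1}\ge u+x$. So $\Lambda^*$ violates it too. If $b\ge\kappa$, then $\Lambda$ violates $(B_{b-\kappa})$, which means that $\Lambda_{n-b+\kappa}\le u-x$. So $\Lambda^*_{n-b+\kappa}=u-x$, also when $x=0$, and $\Lambda^*$ violates that condition too. Hence $\Lambda^*$ has label $(a,b)$.

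(3) By multiplicity one, $\Lambda$ does not occur in $R(p,q)$. By (R2), either $q<n$ and $\Lambda_{n-q}\le\frac{p-q}2-\kappa$, or $p<n$ and $\Lambda_{p+1}\ge\frac{p-q}2+\kappa$. Since $n-1=d-\kappa$, these are the conditions $(A_{n-q-1})$ and $(B_{n-p-1})$. Minimality of the label gives $a<n-q$ or $b<n-p$.
\end{proof}

\subsection{Finite-dimensional quotients of the oscillator representation}

\begin{lemma}\label{finitedim}
Let $D$ be a finite-dimensional $\g$-module whose weights have all coordinates of absolute value at most $\frac{|p'-q'|}2-\kappa$. If $\Hom_\g(\omega_{p',q'},D)\ne0$, then $\min(p',q')\ge n$.
\end{lemma}

\begin{proof}
Passing to a quotient of the image, we may assume that $D$ is an irreducible quotient of $\omega_{p',q'}$. By \cite{Ho}, its $K$-types of minimal degree occur in the joint harmonics, where $K$ is maximal compact in $G_2$. The list of such $K$-types is recalled in \cite{AB,Pa}. By symmetry assume that $T=\frac{p'-q'}2>0$. For partitions $\alpha,\beta$, write $[\alpha,\beta]=(\alpha_1,\alpha_2,\dots,0,\dots,-\beta_2,-\beta_1)$, and let $\ell$ denote the number of parts.

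In the quadratic case $K$ covers $\mathrm U(n/2)$. The highest weights in the joint harmonics are $T+[\alpha,\beta]$, where the first two columns of $\alpha$ have at most $p'$ boxes in total, and those of $\beta$ at most $q'$. All coordinates in $D$ are at most $T-2$. So the first two columns of $\beta$ both have length $n/2$, and $q'\ge n$.

In the hermitian case $K$ covers $\mathrm U(n_1)\times\mathrm U(n_2)$, with $n_1+n_2=n$. The highest weights are $(T+[\alpha,\beta];\,-T+[\gamma,\delta])$, with $\ell(\alpha)+\ell(\delta)\le p'$ and $\ell(\beta)+\ell(\gamma)\le q'$. All coordinates in $D$ lie in $[1-T,T-1]$. So $\ell(\beta)=n_1$ and $\ell(\gamma)=n_2$, and again $q'\ge n$.
\end{proof}

\subsection{Proof of the local results}

\begin{proof}[Proof of Theorem \ref{localtheorem}]
Let $(p,q)$ be the signature of $V$. If the theorem fails, some irreducible subquotient $L$ of $I(p,q)/R(p,q)$ has $\HH(L,\pi)\ne0$. With $a,b,x$ as in Proposition \ref{cover}, we get a non-zero map of $\g\times\g$-modules
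\[ (\omega_{a,b}\boxtimes\omega_{b,a})\otimes D_x\to\pi\boxtimes\pi^\vee. \]
Fix a suitable vector of $\omega_{a,b}$ and a suitable linear form on $\pi$. This gives a non-zero map $\omega_{b,a}\otimes D_x\to\pi^\vee$ for the second copy of $\g$. Pairing it with the surjection $\omega_{p,q}\to\pi$, we find that
\[ \Hom_\g(\omega_{p',q'},D_x^\vee)\ne0,\qquad (p',q')=(p+b,q+a). \]
Now $x=\frac{p'+q'}2-d$ and $\min(p',q')\le n-1$, so
\[ \frac{|p'-q'|}2-x=d-\min(p',q')\ge\kappa. \]
Lemma \ref{finitedim} therefore applies and gives $\min(p',q')\ge n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{localcor}]
If $Z^*$ is non-zero on $R(V)$, then $\pi$ is a quotient of $\omega$. Since $Z^*\ne0$ on $I(s_0)$, Theorem \ref{localtheorem} and (N3) give the converse in the cases they cover.

The other cases are known. For $m=d$ see \cite[\S 8]{Ya}, and for $d<m\le2d$ see \cite[Proposition 11.5]{GQT}. If $m>2d$, then in the remaining cases either $E=F\times F$, or $V$ has Witt index at least $n$. The map $Q$ is then a surjective submersion on the tuples of rank $n$, and it is standard that $R(V)=I(s_0)$. Indeed, by \eqref{push} below, the functions $\Phi$ supported on such tuples give a dense subspace of the Schwartz sections on the big cell, and these generate $I(s_0)$.

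For tempered $\pi$, the form \eqref{JPlanch} is the composition of $Z^*:R(V)\to\pi\otimes\pi^\vee$ with the canonical pairing. A non-zero map to the irreducible module $\pi\otimes\pi^\vee$ is onto, which gives the last assertion.
\end{proof}

\section{Euler factorization}\label{sec:global}

\subsection{The global theorems}

Let $\pi\subset L^2([G_2])$ be an irreducible cuspidal representation. Its theta lift $\theta^\Aut(\pi)$ is spanned by the functions
\[ \theta(\Phi,\varphi)(h)=\int_{[G_2]}\theta(g,h;\Phi)\overline{\varphi(g)}\,dg. \]
If the lift is square-integrable, the automorphic relative character of $\theta^\Aut(\pi)\otimes\pi$ is \cite[\S 4.2]{Sa}
\[ J_\pi^\Aut(\Phi_1\otimes\bar\Phi_2)=\sum_\varphi\langle\theta(\Phi_1,\varphi),\theta(\Phi_2,\varphi)\rangle, \]
summed over an orthonormal basis of $\pi$.

\begin{theorem}\label{globaltheorem}
Let $m\ge d$, and let $\pi$ be cuspidal and tempered.
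\begin{enumerate}
\item The lift $\theta^\Aut(\pi)$ fails to be square-integrable exactly when $m=d+1$ and the global lift of $\pi$ to $V^{(1)}$ is non-zero.
\item In every other case \eqref{Euler} holds, with $c=[E:k]$ if $m>d$ and $c=\frac12[E:k]$ if $m=d$. For $m\ge d+2$ the product converges absolutely.
\end{enumerate}
\end{theorem}

For $m\le d+1$ the square-integrable lifts turn out to be cuspidal, so the formula is the known one. The new range $m\ge d+2$ comes from the next theorem, in which $\pi$ need not be tempered.

\begin{theorem}\label{RIP}
Let $m\ge d+2$ and let $\pi$ be cuspidal. Assume:
\begin{itemize}
\item[$(*)$] there is a finite place $v$, with $E_v$ a field, such that $\pi_v$ occurs for $V_v$ but not for $(V_v)'$.
\end{itemize}
Then $\theta^\Aut(\pi)$ is square-integrable. If $f_s$ is the standard section through $f_{\Phi_1\otimes\bar\Phi_2}$, then $Z(f_s,\varphi_1,\varphi_2)$ is holomorphic at $s_0$, and
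\begin{equation}\label{RIPeq}
\langle\theta(\Phi_1,\varphi_1),\theta(\Phi_2,\varphi_2)\rangle=[E:k]\,Z(f_s,\varphi_1,\varphi_2)\big|_{s=s_0}.
\end{equation}
\end{theorem}

\begin{corollary}\label{conjecture}
The global conjecture of \cite[\S 4.1]{Sa} is true, granting the Arthur parametrization and multiplicity one property which are assumed in its formulation.
\end{corollary}

\begin{corollary}\label{nonvanishing}
Let $\pi$ be cuspidal.
\begin{enumerate}
\item If $\pi$ is tempered and $m\ge d+2$, then $\theta^\Aut(\pi)\ne0$ if and only if every $\pi_v$ occurs for $V_v$.
\item Let $d<m\le2d$, let $V$ have Witt index at most $n$, and suppose that the lifts of $\pi$ to all $V^{(j)}$, $j\ge1$, vanish. Then $\theta^\Aut(\pi)\ne0$ if and only if every $\pi_v$ occurs for $V_v$ and the complete $L$-value $L(s_0+\frac12,\pi)$ is non-zero.
\end{enumerate}
\end{corollary}

\begin{remarks}
\begin{enumerate}
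\item At an unramified place $\pi_v$ always occurs for $V_v$, because $Z^*$ is non-zero on the spherical section. By (N4), condition $(*)$ therefore holds as soon as the Satake eigenvalues at one unramified place with $E_v$ a field have absolute value less than $q_{E_v}^{s_0-1/2}$. This covers tempered representations. By the Jacquet--Shalika bound \cite{JS}, it also covers all $\pi$ with generic Arthur parameter, without the Ramanujan conjecture.

\item For the lift from $\mathrm{Sp}_n$ to the split $\mathrm O_{2n+2}$, which is excluded in \cite{GQT,Sa}, one has $V'=0$. Condition $(*)$ then asks only for a non-trivial unramified component, so it holds for every cuspidal $\pi$.

\item The exception in Theorem \ref{globaltheorem}(1) does arise. Take a cuspidal representation of $\mathrm{SL}_2$ lifted from an anisotropic plane $V_0$, and let $V$ be $V_0$ plus a hyperbolic plane. The discreteness assertion in \cite[\S 4.2]{Sa} should be read with this exception. Likewise, the factor $\frac12$ for $m=d$, which comes from the first term identity, is not displayed there.

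\item Some non-tempered $\pi$ may violate $(*)$ and still have a residual lift. I do not prove \eqref{RIPeq} for those.
\end{enumerate}
\end{remarks}

The proofs occupy the remainder of the paper.

\subsection{Convergence}

\begin{lemma}\label{L2}
For cuspidal $\pi$, the lift $\theta^\Aut(\pi)$ is square-integrable if and only if the global lifts to $V^{(j)}$ vanish for all $j\ge\max(1,2s_0)$.
\end{lemma}

\begin{proof}
Let $P_j\subset G_1$ be the stabilizer of an isotropic subspace of dimension $j$. By Rallis' tower property \cite{Ra84}, the constant terms of the lift along $P_j$ are given by the lifts to $V^{(j)}$, and $\GL_j$ acts on them by a character of absolute value $|\det|_E^{n/2}$. The modular character of $P_j$ is $|\det|_E^{m-j-d+n}$. So the normalized exponent is $(j-2s_0)/2$. Langlands' criterion requires this to be negative whenever the constant term is non-zero.
\end{proof}

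From here until the end of the proof of Theorem \ref{RIP}, assume that $m\ge d+2$, that is, $s_0\ge1$. Call $\beta\in\B$ \emph{regular} if it has the largest possible rank $n^*$. Thus $n^*=n$, except in the \emph{odd alternating case}, where $V$ is symplectic, $n$ is odd and $n^*=n-1$. The $M$-orbit of a regular form is open. Since $Q$ is equivariant, it is a submersion over the regular forms.

\begin{lemma}\label{convergence}
Let $\Phi=\Phi_\infty\otimes\Phi_f\in\Sch(V^n(\A))$, with $\Phi_f$ fixed. Then
\[ \int_{[G_1]}\ \sum_{x\in V^n(k),\ Q(x)\text{ regular}}|\Phi(h^{-1}x)|\,dh \]
is bounded by a continuous seminorm of $\Phi_\infty$.
\end{lemma}

\begin{proof}
Let $r$ be the Witt index, and let $(e_i,e_i^*)_{i\le r}$ be mutually orthogonal hyperbolic pairs. For $t_1\ge\dots\ge t_r\ge1$, let $a(t)$ be the Archimedean torus element which scales $e_i$ by the positive real number of idele norm $t_i$ over $E$. By reduction theory there is a compact set $C$ such that, for $\phi\ge0$,
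\[ \int_{[G_1]}\phi\ll\int\sup_{h\in C}\phi(a(t)h)\prod_i t_i^{-(m-d+n+1-2i)}\,d^\times t. \]
For split even orthogonal groups, a rational reflection is used to arrange $t_r\ge1$.

On this set the vectors $x$ which contribute lie in a fixed lattice. Bound $\Phi_\infty$ by a seminorm times a product of decaying functions of the coordinates. The sum over the $e_i$-coordinates of $x$ is $O(t_i^n)$, and the sums over the other coordinates are $O(1)$. The sum over \emph{non-zero} $e_i^*$-coordinates is $O(t_i^{-A})$, with $A$ as large as we wish.

Put $j=\lfloor(m-n^*)/2\rfloor$, and suppose that $r>j$. If $x$ is orthogonal to $e_1,\dots,e_{j+1}$, then $Q(x)$ has rank at most $m-2j-2<n^*$. So regularity gains a factor $t_{j+1}^{-A}$. The integrand is therefore bounded by $\prod_i t_i^{2i-1-2s_0}$, multiplied by $t_{j+1}^{-A}$ if $r>j$.

Use the variables $y_i=t_i/t_{i+1}\ge1$, where $t_{r+1}=1$. The exponent of $y_i$ is $i(i-2s_0)$ for $i\le j$, and $i(i-2s_0)-A$ for $i>j$. All of these are negative, since $j\le s_0+\frac12<2s_0$.
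\end{proof}

\subsection{Regular Fourier coefficients}

For regular $\beta$, the fiber $\Omega_\beta=Q^{-1}(\beta)$ is smooth, and carries the invariant measure defined by $dx/dQ$. Locally or globally, put
\[ W_\beta(f_s)=\int_N f_s(wb)\psi(-\langle b,\beta\rangle)\,db\qquad(\re s\gg0). \]
The next lemma is classical in substance. I include a proof because the exact constant and the odd alternating case are both needed.

\begin{lemma}\label{Whittaker}
Let $\beta\in\B(k)$ be regular, and let $f_s=\bigotimes_vf_{v,s}$ be an entire smooth section with $f_{v,s_0}=f_{\Phi_v}$ for all $v$. Then $W_\beta(f_s)$ continues holomorphically to $\re s>\frac12$, and its value at $s_0$ is $\int_{\Omega_\beta(\A)}\Phi$.
\end{lemma}

\begin{proof}
First work at one place. The functions $u_s(b)=f_s(wb)$ have polynomial growth, of an order which depends only on $s$ and is locally bounded in $s$. Their Fourier transforms $\hat u_s$ form an entire family of distributions on $\B$.

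I claim that on the regular set they form an entire family of smooth functions. Right translation of $f_s$ by $M$ acts on $\hat u_s$ through the linear action on $\B$, up to a character depending holomorphically on $s$. In the non-Archimedean case, $\hat u_s$ is thus invariant under a fixed open subgroup of $M$, whose regular orbits are open. In the Archimedean case, all derivatives of $\hat u_s$ by the enveloping algebra of $M$ come from entire sections. They therefore lie in one local Sobolev space, locally uniformly in $s$. The vector fields of $M$ span the tangent space at a regular point, so Sobolev's lemma gives the claim.

Hence $W_\beta(f_s)=\hat u_s(\beta)$ is entire. Moreover,
\begin{equation}\label{push}
f_\Phi(wb)=\int_{V^n}\Phi(x)\psi(\langle b,Q(x)\rangle)\,dx.
\end{equation}
So $\hat u_{s_0}$ is the push-forward of $\Phi\,dx$ by $Q$, and
\begin{equation}\label{localSW}
W_\beta(f_{v,s})\big|_{s=s_0}=\int_{\Omega_\beta(k_v)}\Phi_v.
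\end{equation}

It remains to control the Euler product. Let $v$ be a place where all data, including $\beta$, have good reduction. For an integer $l\ge0$, the spherical section at $s=s_0+l$ comes from the unramified Schwartz function of $V$ plus $l$ hyperbolic planes. By \eqref{localSW} for that space, the local factor at $s_0+l$ is $q_v^{-\dim\Omega}\#\Omega(\mathbb F_{q_v})$, where $\Omega$ is the corresponding fiber.

If $n^*=n$, Witt's theorem shows that $\Omega(\mathbb F_{q_v})$ is the quotient of the isometry group in dimension $m+2l$ by one in dimension $m+2l-n^*$. In the odd alternating case $\Omega$ is a vector bundle over such a quotient, which does not change the normalized count. By the order formulas for finite classical groups, the count is a product of a bounded number of factors $(1\pm q_v^{-e})^{\pm1}$. The signs do not depend on $l$, and each $e$ has the form $s+\alpha$ with $\alpha\ge\frac12$, or $2s+\alpha$ with $\alpha\ge1$.

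The local factor is analytic in $q_v^{-s}$ near $0$, so it is given by the same formula for all $s$. The Euler product thus converges absolutely and locally uniformly for $\re s>\frac12$. Multiplying the identities \eqref{localSW} finishes the proof.
\end{proof}

\begin{proposition}\label{Fourier}
Let $\beta$ and $f_s$ be as in the lemma, with $f_s$ a family. The $\beta$-th Fourier coefficient $\E_\beta(1,f_s)$ along $N$ is holomorphic at $s_0$, and
\[ \int_{[G_1]}\sum_{x\in\Omega_\beta(k)}\Phi(h^{-1}x)\,dh=[E:k]\,\E_\beta(1,f_s)\big|_{s=s_0}. \]
\end{proposition}

\begin{proof}
The set $\PP(k)\backslash\GG(k)$ consists of the maximal isotropic subspaces. Its $N(k)$-orbits are indexed by the intersection $U\subset E^n$ with the diagonal. The orbit of $U$ contributes to $\E_\beta$ only if $U$ lies in the radical of $\beta$. The contribution of $U=0$ is $W_\beta(f_s)$.

Suppose that $n^*=n$. By Lemma \ref{Whittaker}, the value of $\E_\beta(1,f_s)$ at $s_0$ is $\int_{\Omega_\beta(\A)}\Phi$. If $\Omega_\beta(k)$ is empty, so is $\Omega_\beta(\A)$, by the Hasse principle. Otherwise, by Witt's theorem, $G_1$ is transitive on both the rational and the adelic points. The stabilizer $H$ is the isometry group of a space of dimension $m-n\ge2$, and $m-n\ge3$ in the quadratic case. The Tamagawa measures of $G_1$ and $H$ have the same convergence factors, so their quotient is our measure on $\Omega_\beta(\A)$. The left-hand side therefore unfolds to $\operatorname{vol}([H])\int_{\Omega_\beta(\A)}\Phi$, and \eqref{tau} applies.

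In the odd alternating case, choose a basis so that $\beta=\beta_0\oplus0$. The radical of $\beta$ gives a second contribution. It is $W_{\beta_0}$ of the restriction of $f_s$ to $\mathrm O(n-1,n-1)$. This restriction is a section with parameter $s+\frac12$, which at $s=s_0$ comes from $\Phi(\cdot,0)$. Applying Lemma \ref{Whittaker} in ranks $n$ and $n-1$, we get
\[ \E_\beta(1,f_s)\big|_{s=s_0}=\int_{\Omega_{\beta_0}(\A)}\Big(\int_{x^\perp(\A)}\Phi(x,y)\,dy+\Phi(x,0)\Big)dx. \]
On the other side, $\Omega_\beta=\{(x,y):x\in\Omega_{\beta_0},\ y\in x^\perp\}$. Unfold the sum over $x$. The stabilizer is the symplectic group of $Y=x^\perp\ne0$, and Siegel's mean value formula
\[ \int_{[\mathrm{Sp}(Y)]}\sum_{y\in Y(k)}\phi(h^{-1}y)\,dh=\int_{Y(\A)}\phi+\phi(0) \]
gives the same expression.
\end{proof}

\subsection{A Siegel--Weil formula without regularization}

Fix a finite place $v$. Let $\Sch_0\subset\Sch(V_v^n)$ be the $\GG_v$-submodule generated by the functions on whose support $Q$ is regular. Its image $R_0\subset R(V_v)$ is non-zero, since $f_\Phi(w)=\int\Phi$.

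\begin{proposition}\label{SW}
Let $\Phi=\Phi_v\otimes\Phi^v$, with $\Phi_v\in\Sch_0$ and with $\Phi^v$ factorizable and $\KK$-finite. Let $f_s^v$ be the standard section through $f_{\Phi^v}$.
\begin{enumerate}
\item For each finite-adelic $g_f$, the integral $\int_{[G_1]}|\Theta(g_\infty g_f,h;\Phi)|\,dh$ is bounded by a constant times a power of $\|g_\infty\|$.
\item There is a family $f_{v,s}$ through $f_{\Phi_v}$ such that, with $f_s=f_{v,s}\otimes f^v_s$, the series $\E(g,f_s)$ is holomorphic at $s_0$, and for all $g\in\GG(\A)$
\begin{equation}\label{SWeq}
\int_{[G_1]}\Theta(g,h;\Phi)\,dh=[E:k]\,\E(g,f_s)\big|_{s=s_0}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Both assertions are preserved by linear combinations and by translation under $\GG_v$. So we may assume that $Q$ is regular on the support of $\Phi_v$.

(1) By weak approximation there is $\gamma\in\GG(k)$ such that the $v$-component of $\gamma g_f$ fixes $\Phi_v$, up to the central $\CC^1$. Then $\Theta(g,h;\Phi)=\Theta(1,h;\gamma g\Phi)$, and only vectors with regular $Q(x)$ contribute to the last series. The finite part of $\gamma g\Phi$ is fixed, and the seminorms of its Archimedean part grow polynomially in $g_\infty$. Now apply Lemma \ref{convergence}.

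(2) Choose $\xi\in C_c^\infty(N_v)$ such that $\hat\xi(\beta)=\int\xi(b)\psi(\langle b,\beta\rangle)\,db$ is the characteristic function of a compact open set of regular forms containing $Q(\operatorname{supp}\Phi_v)$. Let $f'_{v,s}$ be the standard section through $f_{\Phi_v}$, and set
\[ f_{v,s}(g)=\int_{N_v}\xi(b)f'_{v,s}(gb)\,db. \]
This is a family, and it passes through $f_{\Phi_v}$ because $(\hat\xi\circ Q)\Phi_v=\Phi_v$.

Let $g\in\GG(\A^v)$. Then $\E_\beta(g,f_s)=\hat\xi(\beta)\,\E_\beta(g,f'_{v,s}\otimes f_s^v)$, which vanishes identically in $s$ unless $\beta$ is regular. For regular $\beta$, Proposition \ref{Fourier} applies to the translate of $f_s$ by $g$. Hence every Fourier coefficient at $g$ of the polar part of $\E$ at $s_0$ is zero. So the polar part vanishes on $\GG(k)\GG(\A^v)$, which is dense in $\GG(\A)$, and $\E$ is holomorphic at $s_0$.

Summing Proposition \ref{Fourier} over regular $\beta$, as Lemma \ref{convergence} permits, gives \eqref{SWeq} for $g\in\GG(\A^v)$. Both sides are left invariant under $\GG(k)$ and right invariant under a compact open subgroup at $v$. By weak approximation they agree everywhere.
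\end{proof}

\subsection{The inner product formula and its consequences}

\begin{proof}[Proof of Theorem \ref{RIP}]
Let $v$ be as in $(*)$. A non-zero global lift to $V^{(j)}$ with $j\ge2s_0$ would make $\pi_v$ occur for $V_v^{(j)}$, and hence for $(V_v)'$. So $\theta^\Aut(\pi)$ is square-integrable, by Lemma \ref{L2}.

We may assume that all vectors are factorizable. Fix their components away from $v$, and hence the standard section $f^v_s$, and let the components at $v$ vary. The left-hand side of \eqref{RIPeq} is linear in $\Phi_v=\Phi_{1,v}\otimes\bar\Phi_{2,v}$, so it extends to $\Sch(V_v^n)=\omega_v\otimes\bar\omega_v$. It is invariant under $G_{1,v}$ and under $G_{2,v}\times G_{2,v}$. By (N1) it defines an element
\[ \mathcal P\in\HH(R(V_v),\pi_v). \]

Let $e\ge0$ be the least integer such that
\[ (s-s_0)^eZ(f_{v,s}\otimes f_s^v,\varphi_1,\varphi_2) \]
is holomorphic at $s_0$ for all families $f_{v,s}$ and all $\varphi_{1,v},\varphi_{2,v}$. It exists because the factor away from $v$ is a fixed meromorphic function, and the local poles have bounded order. A family at $v$ is a finite combination of standard sections with entire coefficients. So the value of this expression at $s_0$ depends only on $f_{v,s_0}$, and defines an element
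\[ \lambda\in\HH(I_v(s_0),\pi_v). \]

Suppose that $e>0$, so that $\lambda\ne0$. By Proposition \ref{SW}(2) and \eqref{basic}, through every element of $R_0$ there passes a family whose zeta integral is holomorphic at $s_0$. Thus $\lambda$ vanishes on $R_0$, contrary to Lemma \ref{rigidity}. Therefore $e=0$.

Now let $\Phi_v\in\Sch_0$. By definition, the value of $\mathcal P$ is
\[ \int_{[G_1]}\int_{[G_2]^2}\Theta((g_1,g_2),h;\Phi)\overline{\varphi_1(g_1)}\varphi_2(g_2)\,dg_1dg_2\,dh. \]
Modulo a compact open subgroup fixing the data, $[G_2]^2$ is covered by finitely many finite-adelic translates of an Archimedean Siegel set. On these the cusp forms decay rapidly. Proposition \ref{SW}(1) therefore allows us to integrate over $[G_1]$ first. By \eqref{SWeq} and \eqref{basic}, $\mathcal P=[E:k]\lambda$ on $R_0$. By Lemma \ref{rigidity}, the same equality holds on all of $R(V_v)$. This is \eqref{RIPeq}.
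\end{proof}

\begin{proof}[Proof of Theorem \ref{globaltheorem}]
By (N4), a tempered $\pi$ has no non-zero lift to a space of dimension at most $d-2$ in the tower. The spaces in Lemma \ref{L2} all have dimension at most $d-2$, except for $V^{(1)}$ when $m=d+1$. This proves (1).

It also shows that a square-integrable lift is cuspidal or zero if $m\le d+1$. For $m=d+1$, formula \eqref{RIPeq} is then \cite[Theorem 1.2]{GQT}. For $m=d$ it holds with $\frac12[E:k]$ in place of $[E:k]$ \cite[\S 10]{Ya}. The reason is that at $s_0=0$ the Eisenstein series is twice the regularized average of the theta series \cite[\S 1]{GQT}. For $m\ge d+2$, condition $(*)$ holds by the first remark above, and Theorem \ref{RIP} gives \eqref{RIPeq}.

In each case the local integrals converge at $s_0$. Hence, for a large finite set $S$ of places,
\[ \langle\theta(\Phi_1,\varphi_1),\theta(\Phi_2,\varphi_2)\rangle
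=c\,\frac{L^S(s_0+\frac12,\pi)}{\Delta^S(s_0)}\prod_{v\in S}Z(f_{\Phi_{1,v}\otimes\bar\Phi_{2,v}},\varphi_{1,v},\varphi_{2,v}). \]
The right-hand side is continuous in the Archimedean Schwartz topology, and so is each value of a theta lift. Thus the identity extends from Fock vectors to all smooth $\Phi_i$. Summing over an orthonormal basis of pure tensors and using \eqref{JPlanch}, we obtain \eqref{Euler}. For $s_0\ge1$, temperedness makes the Euler product absolutely convergent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conjecture}]
The conjecture concerns discrete automorphic representations $\pi_1\otimes\pi$, where $\pi$ is tempered with parameter $\phi$, and $\pi_1$ is everywhere its local theta lift. The parameter of $\pi_1$ is the sum of $\phi$ and the irreducible representation of the Arthur $\mathrm{SL}_2$ of dimension $m-d$. Being tempered and discrete, $\pi$ is cuspidal \cite{Wa}.

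Suppose that we were in the exceptional case of Theorem \ref{globaltheorem}. The lift to $V^{(1)}$ would be cuspidal. By (N4) and strong multiplicity one, $\phi$ would contain the trivial representation. Then $\phi\oplus1$ would not be a discrete parameter, contrary to the existence of $\pi_1$.

So $\theta^\Aut(\pi)$ is square-integrable. By Howe duality it is zero or isomorphic to $\pi_1$, and in the second case it equals $\pi_1$ by multiplicity one. Either way, the relative character of $\pi_1\otimes\pi$ is $J^\Aut_\pi$, and Theorem \ref{globaltheorem} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonvanishing}]
In (1), the product \eqref{Euler} converges absolutely. It is therefore non-zero exactly when all its factors are, and Corollary \ref{localcor} applies.

In (2), necessity is \cite[Theorem 1.3(i)]{GQT}. Conversely, suppose that all local lifts are non-zero. Then \cite[Theorem 1.2(ii)]{GQT} expresses the inner product as $[E:k]L(s_0+\frac12,\pi)$ times the product of the normalized local zeta integrals on the spaces $R(V_v)$. By Corollary \ref{localcor}, none of these functionals is zero.
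\end{proof}

\end{document}
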